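\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\title[Ordinary primes]{Serre's conjecture on ordinary primes for abelian varieties of Mumford--Kuga type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\sO}{\mathcal O}
\newcommand{\sA}{\mathcal A}
\newcommand{\sP}{\mathcal P}
\newcommand{\sV}{\mathcal V}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fP}{\mathfrak P}
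\newcommand{\fr}{\mathfrak r}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fz}{\mathfrak z}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\eps}{\epsilon}

\begin{document}

\begin{abstract}
We study the Newton polygon jumping locus of an abelian variety over a number field. Our main result proves Serre's conjecture on ordinary primes, with a power saving, whenever all simple factors of the Mumford--Tate group are of type $A_1$. This covers the fibers of all Mumford and Kuga families over quaternionic Shimura varieties, of any dimension and any signature. The proof uses congruences between points of a Hecke orbit in an orthogonal Shimura variety of very large dimension.
\end{abstract}

\maketitle

\section{Introduction}
Deuring's formula counts the supersingular fibers in a family of elliptic curves in characteristic $p$. Sheng and Zuo \cite{SZ} found the corresponding formula for the families which Mumford \cite{Mu} attached to a quaternion algebra split at one real place. One can also fix an abelian variety over a number field and let the prime vary. There is then no Hasse invariant to count with, and it is not known in general that a single fiber is ordinary. A conjecture attributed to Serre says that, after a finite extension of the ground field, the ordinary primes have density one.

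In this paper we prove the conjecture for all abelian varieties which arise from quaternion algebras, split at any number of real places. Let $A$ be an abelian variety over a number field $K\subset\C$, and let $G$ be its Mumford--Tate group.

\begin{assumption}\label{ass}
Every simple factor of $G^{ad}_\C$ is isomorphic to $\mathrm{PGL}_2$.
\end{assumption}

We then say that $A$ is of \emph{Mumford--Kuga type}. Each $\Q$-simple factor of $G^{ad}$ comes from a quaternion algebra $D$ over a totally real field. Let $n(A)$ be the largest number of real places at which one of these algebras is split. The non-CM fibers of a Mumford family have $n(A)=1$. The assumption also holds for every $A$ whose endomorphism algebra contains a field of degree $\dim A$, for instance a CM field acting with arbitrary signature.

\begin{theorem}\label{main}
Let $A$ satisfy Assumption \ref{ass}. After a finite extension of $K$, the number of primes of $K$ of norm at most $X$ at which $A$ does not have ordinary reduction is $O_\eps(X^{\vartheta+\eps})$ for every $\eps>0$, where
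$$
\vartheta=\max\Big(\frac34,\ \frac{2n(A)}{2n(A)+1}\Big)<1.
$$
In particular, Serre's conjecture holds for $A$.
\end{theorem}

The method treats each Newton stratum separately. Consider a factor of $G^{ad}$ whose algebra $D$ is split at $n$ real places. In \S\ref{model} we attach to it an abelian variety $B$ of unitary type. At a prime $v$ of degree one, the $p$-divisible group of $B$ has $n$ pairs of factors of height two and dimension one, and its other factors are \'etale or multiplicative. Let $s(v)$ be the number of supersingular pairs.

\begin{theorem}[Theorem \ref{count}, Lemma \ref{frob}]\label{strata}
The number of primes $v$ of degree one and norm at most $X$ with $s(v)=s$ is
$$
O_\eps\big(X^{\frac{2n}{2n+s}+\eps}\big)\ \text{ if }1\leq s\leq \tfrac n2,\qquad
O(1)\ \text{ if }\tfrac n2<s<n,\qquad
O_\eps\big(X^{\frac34+\eps}\big)\ \text{ if }s=n.
$$
\end{theorem}

\begin{remark}
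Serre proved the conjecture for elliptic curves \cite{Se}, and Ogus, following Katz, proved it for abelian surfaces \cite{Og}. For Mumford's fourfolds it is due to Noot \cite{No}, and Pink \cite{Pi} treated further varieties with $\End(A)=\Z$. For later results, under restrictions on the dimension, the signature or the coefficient field, see \cite{Su}, \cite{Fi}, \cite{WZ}, \cite{CL}. The basic tool in these works is that a Frobenius trace which is divisible by $p$ and satisfies the Weil bound has few possible values. In the present setting this argument applies to the strata with $s\geq n/2$, so it settles the conjecture when $n\leq 2$. Theorem \ref{main} has no restriction on $n$. For elliptic curves the exponent $3/4$ is that of Elkies and Murty \cite{El}. We do not prove Serre's conjecture outside Assumption \ref{ass}. For example, we say nothing about a generic abelian threefold.
\end{remark}

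The idea of the proof is the following. The algebra $D$ is a quadratic space, and a normalized Frobenius is a vector $\varpi$ in it. We add a definite quadratic space $U$ of very large dimension $k$ and consider Hecke translates of a power of $B$ under the Clifford group of $D\oplus U$. Modulo $v$, the reflections of $F\varpi\oplus U$ become quasi-isogenies, so that many of these translates become isomorphic. The isomorphisms respect certain endomorphisms of the Lie algebra which do not depend on $v$, and they respect \emph{more} of them when $v$ is not ordinary. Each such endomorphism provides $k$ further variables for an auxiliary modular form. If there were too many non-ordinary primes, the congruences would force this form to vanish on a set too dense to be its zero set.

Several ingredients are borrowed. The unitary model is Deligne's \cite{De}, the Clifford construction is that of Kuga and Satake, and enlarging the quadratic space is a familiar device for orthogonal Shimura varieties (see \cite{MP}). Propagating the zeros of an auxiliary polynomial by congruences at many primes goes back to Dobrowolski \cite{Do}. For other ways of passing from the reductions of an abelian variety to global statements, see \cite{Bo} and \cite{XY}.

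In \S\ref{model} we construct $B$ and normalize its Frobenius. In \S\ref{clifford} we introduce the Hecke translates, the modular forms and the congruences. Section \ref{lattices} contains the main step, which lowers the level of a translate by one congruence. The auxiliary form is constructed in \S\ref{final}, where the theorems are proved.

\section{A unitary model and its normalized Frobenius}\label{model}
Fix a $\Q$-simple factor of $G^{ad}$. It comes from a quaternion algebra $D$ over a totally real field $F$ of degree $d$, with ring of integers $\sO$. Let $\Sigma$ be the set of real places at which $D$ is split, and put $n=|\Sigma|\geq1$. Write $D=F\oplus W$, where $W$ is the space of trace zero elements. Let $Q(x)=(x,x)$ be the reduced norm. The space $W$ is the Lie algebra of the factor. Its Hodge structure is given by elements $J_\sigma\in W\otimes_{F,\sigma}\R$ with $J_\sigma^2=-1$, for $\sigma\in\Sigma$.

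For $x\in F$ we write $|x|$ for the largest absolute value of a conjugate of $x$. We call $x$ \emph{balanced} if the absolute values of its conjugates have bounded ratios. By the unit theorem, any $x\neq0$ becomes balanced after multiplication by the square of a unit.

Choose a CM quadratic extension $L$ of $F$ inside $D$, and let $V=D$, viewed as a left $L$-vector space. The reduced norm is a hermitian form $H$ on $V$. Right multiplication identifies $W$ with the space of skew-hermitian elements of trace zero in $\End_L(V)$. Put $\psi=\mathrm{tr}_{L|\Q}(\xi H)$ with $\xi\in L$ purely imaginary. Define a complex structure on $V\otimes\R$ by $J_\sigma$ at $\sigma\in\Sigma$, and by a square root of $-1$ in $L\otimes_{F,\sigma}\R$ at the other places. We can choose the signs of $\xi$ and of these roots so that $\psi$ is a polarization. We obtain an isogeny class of abelian varieties, in which we choose a principally polarized member $B$. An order of $L$ acts on $B$. We denote the Rosati involution by $\dagger$.

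The varieties $A$ and $B$ lie over the same point of the adjoint Shimura variety of $D$, so $B$ is defined over $\bar\Q$ (see \cite{De}). As $W$ contains no nonzero Hodge class, $\End^0_L(B)=L$. Enlarge $K$ so that it contains the Galois closure of $L$, and so that $B$ is semistable and defined over $K$ with its polarization and endomorphisms. Hodge classes on abelian varieties are absolutely Hodge \cite{De2}. So we may also assume that, for every $\ell$, the group $\Gal_K$ acts on $V_\ell A$ through $G(\Q_\ell)$, and that its two actions on $W\otimes\Q_\ell$ coming from $A$ and $B$ agree.

Call a prime $v$ of $K$ \emph{good} if $K_v=\Q_p$ and $p$ is larger than a suitable constant. Only $O(X^{1/2})$ primes of norm at most $X$ are not good.

\begin{lemma}\label{reduction}
Let $v$ be good. If the varieties $B$ attached to all $\Q$-simple factors of $G^{ad}$ are ordinary at $v$, then so is $A$.
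\end{lemma}
\begin{proof}
If $B$ is ordinary, the decomposition group at $v$ fixes a line in each two dimensional $L$-eigenspace of $V_pB\otimes\bar\Q_p$. Hence its image in $G(\bar\Q_p)$ lies in a Borel subgroup. So $V_pA\otimes\bar\Q_p$ is a successive extension of crystalline characters of $\Gal_{\Q_p}$. These are unramified twists of integral powers of the cyclotomic character. Thus all Newton slopes of $A$ at $v$ are integers.
\end{proof}

\begin{lemma}\label{irred}
For every prime $\fl$ of $F$, the $F_\fl[\Gal_K]$-module $W_\fl$ is irreducible.
\end{lemma}
\begin{proof}
It is semisimple by Faltings \cite{Fa}. If it is reducible, it contains a stable line. If this line is isotropic, a stable complement to it in its orthogonal is an anisotropic stable line. In both cases a nonzero vector of $W_\fl$ is fixed by a subgroup of index at most two. By Faltings' theorem on endomorphisms, this contradicts $\End_L^0(B)=L$.
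\end{proof}

Fix an $\sO$-lattice $W_0\subset W$ which is integral, i.e., $(W_0,W_0)\subset\sO$, and whose completion is stable under $\Gal_K$. Put $D_0=\sO\oplus W_0$.

Let $v$ be good. Then $p$ splits completely in $L$. Each real place $\sigma:F\to K$ gives a prime $\fp_\sigma=\sigma^{-1}(v)$ of $F$ and an eigenspace $\Lie_\sigma$ in the Lie algebra of $B$ or of its reduction $B_v$. For a prime $\fP$ of $L$ over $\fp_\sigma$, the group $B_v[\fP^\infty]$ has height two. Its dimension is $1$ if $\sigma\in\Sigma$, and is $0$ or $2$ otherwise. Let $S_v\subset\Sigma$ be the set of $\sigma$ for which it is supersingular, so that $s(v)=|S_v|$.

\begin{lemma}\label{frob}
For every good $v$ there are $\alpha\in\sO$ and $w\in\End(B_v)$ such that $\varpi=\alpha+w$ has the following properties.
\begin{itemize}
\item[(i)] For every place of $\bar K$ over $v$, $w$ acts on the prime-to-$p$ Tate module as an element of $W_0\otimes\hat\Z^p$.
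\item[(ii)] The element $a=Q(\varpi)=\alpha^2+Q(w)$ of $\sO$ is balanced, and $(a)$ is the product of $\prod_{\sigma\in\Sigma}\fp_\sigma$ and an integral ideal of bounded norm. Moreover $Q(w)$ is totally positive.
\item[(iii)] For $\sigma\in\Sigma$, $\varpi$ acts by zero on $\Lie_\sigma(B_v)$, and $\sigma\in S_v$ if and only if $\alpha\in\fp_\sigma$.
\end{itemize}
If $s(v)>n/2$, then $\alpha=0$ and $s(v)=n$.
\end{lemma}
\begin{proof}
Let $\pi$ be the Frobenius of $B_v$, with trace $\tau$ and determinant $\delta$ over $L$. From $\pi^\dagger\pi=p$ we get $\delta\bar\delta=p^2$. The valuation of $\delta$ at $\fP$ is the dimension of $B_v[\fP^\infty]$. Let $\fz$ be the product of the $\fP$ for which this dimension is two. Then $\pi$ is divisible by $\fz$ on $B_v[p^\infty]$, and $(\delta/p)=\fz/\bar\fz$.

By Hilbert 90, $\delta/p=z/\bar z$ with $z\in L^*$. The ideal $\fz z^{-1}$ is invariant under conjugation, and such ideals form finitely many classes modulo $F^*$. So we may assume that $\fz z^{-1}$ is integral, of bounded norm, and divisible by a fixed integer as divisible as we need. Put $\varpi=\pi/z\in\End(B_v)$. Then $\varpi^\dagger=(\tau-\pi)/z$. Hence $\alpha=\tau/2z$ lies in $\sO$, the element $w=\varpi-\alpha$ is skew of trace zero and satisfies (i), and $a=\varpi^\dagger\varpi=p/z\bar z$. This gives the ideal $(a)$, and we balance $a$ by multiplying $z$ by a unit of $\sO$. As $a$ has valuation one at $\fp_\sigma$ for $\sigma\in\Sigma$, it is not a square. So $w\neq0$, and $Q(w)=w^\dagger w$ is totally positive.

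For $\sigma\in\Sigma$ the element $z$ is a unit above $\fp_\sigma$. Since $\pi$ kills the Lie algebra, and $B_v[\fP^\infty]$ is supersingular exactly when $\tau\in\fP$, we get (iii). Finally, the norm of $\alpha$ is $O(p^{n/2})$ by (ii), and it is divisible by $p^{s(v)}$ by (iii).
\end{proof}

From now on we fix one of the following two situations.
\begin{itemize}
\item[(I)] $S\subset\Sigma$ is a subset, and $\sP$ is the set of good $v$ with $S_v=S$ and $\alpha\neq0$. Put $E=D$, $E_0=D_0$, $r=4$ and $h=2n+|S|$.
\item[(II)] $S=\Sigma$, and $\sP$ is the set of good $v$ with $\alpha=0$. Put $E=W$, $E_0=W_0$, $r=3$ and $h=2n$.
\end{itemize}
In both cases $r=\dim_FE$, and $\varpi\in E_0\otimes\hat\Z^p$ for $v\in\sP$. By Lemmas \ref{reduction} and \ref{frob}, Theorems \ref{main} and \ref{strata} follow from the next result.

\begin{theorem}\label{count}
The number of $v\in\sP$ of norm at most $X$ is $O_\eps(X^{\frac{rn}{2h}+\eps})$.
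\end{theorem}

\section{A Clifford enlargement and congruences between Hecke translates}\label{clifford}
Let $k$ be a large integer, to be chosen in \S\ref{final}. In the rest of the paper $X$ tends to infinity, and implied constants may depend on all data fixed before $X$, including $k$.

\subsection{Points}
Let $U=F^k$ with $Q(u)=\sum u_i^2$. Choose pairwise anticommuting integral matrices $e_+,e_-,e_1,\dots,e_k$ such that $e_+$ is symmetric with square $1$ and the others are skew with square $-1$. The regular representation of a Clifford algebra on its monomial basis provides them. They act on a power $\sA$ of $B$, which we equip with the product polarization, again denoted by $\psi$. Let $T$ be the adelic Tate module of $\sA$. We embed $D\oplus U$ in $\End(H_1(\sA,\Q))$ by
\begin{equation}\label{embed}
\alpha+w+u\longmapsto \alpha e_-+we_++\sum u_ie_i .
\end{equation}
Then $x^\dagger=-x$ and $x^\dagger x=Q(x)$ for all $x\in D\oplus U$. Let $\Gamma$ be the algebraic group over $F$ generated by the anisotropic vectors of $E\oplus U$. Conjugation by such a vector $t$ acts on $E\oplus U$ as $-s_t$, where $s_t$ is the reflection in $t$. Put $\Lambda_0=E_0\oplus\sO^k$. We use the same letter for a lattice and its completion.

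Define two endomorphisms of $\Lie(\sA)$ by
$$
\theta_1=e_--e_+\ \text{ on }\bigoplus_{\sigma\in\Sigma}\Lie_\sigma,\qquad
\theta_2=e_+\ \text{ on }\bigoplus_{\sigma\in S}\Lie_\sigma,
$$
and by zero on the remaining eigenspaces.

\begin{definition}
A \emph{point} is a pair $y=(g,\nu)$, with $g\in\Gamma(\A_{F,f})$ and $\nu\in F$ totally positive, such that $gT$ is self-dual for $\psi(\nu^{-1}\cdot,\cdot)$. Its \emph{lattice} is $\Lambda_y=g\Lambda_0g^{-1}\subset(E\oplus U)\otimes\A_f$. Its \emph{denominator} is the least positive integer whose products with $g^{\pm1}$ and $\nu^{\pm1}$ preserve $T$.
\end{definition}

A point defines a principally polarized abelian variety $A_y$ over $\bar K$, quasi-isogenous to $\sA$, with Tate module $gT$. Its Lie algebra is that of $\sA$, so it carries $\theta=(\theta_1,\theta_2)$. The group $\Gal_K$ acts on points by conjugating $g$. On $E\oplus U$ this action preserves $E_0$ and is trivial on $U$.

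\subsection{Modular forms}
By a \emph{form} we mean an integral Siegel cusp form of level one and genus $\dim\sA$, with values in a power of the Hodge line bundle tensored with the even polynomial functions on $\End(\Lie)^{\oplus2}$. Its weight is the exponent of the Hodge bundle. A form $f$ has a value $f(y)$ at $(A_y,\theta)$, which does not change if $\theta$ is replaced by $-\theta$.

We use three standard facts (see \cite{FC}, Ch. V). Forms extend over $\Z$ to semiabelian schemes. Their coefficients have bounded Petersson norm. Finally, since the Hodge bundle is ample on the minimal compactification, finitely many forms of one weight map the complex moduli space of pairs $(A',\theta')$ to a projective space with finite fibers.

Let $\St$ be the $F$-variety of isometric embeddings $u:E\to E\oplus U$. Let $\St_\R$ and $\St_\C$ be small neighborhoods of the inclusion in $\St(F\otimes\R)$ and $\St(F\otimes\C)$.

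If two anisotropic vectors $x,x'$ of equal norm are close, then $s_{x+x'}s_x$ is close to the identity, sends $x$ to $x'$, and has totally positive spinor norm. Apply this successively to an orthogonal basis of $E$. For each $F$-rational $u\in\St_\R$ we obtain a product $g$ of $2r$ vectors with $g^{-1}xg=u(x)$ for $x\in E$. So we get a point $y_u=(g,g^\dagger g)$, whose denominator is polynomially bounded in the height of $u$. It satisfies
\begin{equation}\label{yu}
\Lambda_{y_u}\cap E=u^{-1}(\Lambda_0),\qquad \Lambda_{y_u}\cap U\cong\Lambda_0\cap u(E)^\perp .
\end{equation}

\begin{lemma}\label{coordinates}
There are forms $f_0,\dots,f_{hk}$ of the same weight, a point $u_*\in\St_\R$, and a holomorphic submersion $\Phi$ from a neighborhood of $u_*$ in $\St_\C$ to $\C^{hk}$, such that $f_0(y_u)\ne0$ and $\Phi(u)=(f_i(y_u)/f_0(y_u))_{1\le i\le hk}$ for all $F$-rational $u$ near $u_*$.
\end{lemma}
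\begin{proof}
Let $\sigma\in\Sigma$. The Hodge filtration on the $\sigma$-part of $H_1(\sA,\C)$ is the kernel of an isotropic vector $\omega_\sigma\in W\otimes_{F,\sigma}\C$. The vector $w_\sigma=-iJ_\sigma$ is orthogonal to $\omega_\sigma$ and acts on $\Lie_\sigma(\sA)$ as $e_+$. At the places outside $\Sigma$, the complex structure commutes with $\Gamma$.

For $u\in\St_\C$, replace $\omega_\sigma$ and $w_\sigma$, and in Case (I) also the vector $1\in D$, by their images under $u$. The kernel of $u(\omega_\sigma)$ is Lagrangian, and it is preserved by the vectors orthogonal to $u(\omega_\sigma)$. So we get a holomorphic family of marked pairs $(A_u,\theta_u)$ with lattice $H_1(\sA,\Z)$. For rational $u$, the element $g$ identifies $(A_u,\theta_u)$ with $(A_{y_u},\theta)$.

Suppose that $\omega$ is a nonzero isotropic vector and that $x\perp\omega$ satisfies $\omega x=0$. Taking the commutator with a vector not orthogonal to $\omega$ gives $x\in\C\omega$. Hence the marked pair determines the lines $\C u(\omega_\sigma)$ for $\sigma\in\Sigma$. Modulo these lines it determines $u(w_\sigma)$ for $\sigma\in S$, and in Case (I) also $u(1-w_\sigma)$ for $\sigma\in\Sigma$. Altogether these are the images of $h$ linearly independent vectors of $E\otimes\C$. The tangent space of $\St_\C$ at the inclusion contains $\Hom_F(E,U)\otimes\C$, so the family has rank at least $hk$.

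Composing with a map with discrete fibers does not lower the generic rank. So $hk$ ratios of forms are analytically independent on $\St_\C$. The locus where $f_0$ vanishes or these ratios are not submersive lies in a proper analytic subset, which cannot contain $\St_\R$.
\end{proof}

For a homogeneous polynomial $P$ we write $P(y)=P(f_0(y),\dots,f_{hk}(y))$.

\begin{lemma}\label{liouville}
Let $y$ be a point of denominator at most $X^C$, with $C$ fixed.
\begin{itemize}
\item[(i)] If the $f_i(y)$ are not all zero, they define a projective point of logarithmic height $O(\log X)$.
\item[(ii)] Let $P$ have degree $\Delta$ and integer coefficients of size $X^{O(\Delta)}$. Let $K'|K$ be finite. Suppose that there are $R$ primes of $K'$, of residue characteristic $p>X/2$, such that $P(y)$ is divisible by $p$ at every place of $\bar K$ above them. If $P(y)\neq0$, then $R\ll[K':\Q]\,\Delta$.
\end{itemize}
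\end{lemma}
\begin{proof}
There are isogenies of degree $X^{O(1)}$ between $\sA$ and $A_y$. So the Faltings height of $A_y$ is $O(\log X)$, and an integer of size $X^{O(1)}$ makes $\theta$ integral on the N\'eron model of $A_y$. At an infinite place, $\nu$ rescales the metric on each $\Lie_\sigma$ by a scalar, so the operator norm of $\theta$ does not depend on $y$. Thus the positive parts of $\log\|f_i(y)\|$, summed over all places and normalized by the degree, are $O(\log X)$. The product formula for the Hodge bundle of $A_y$ gives (i). It also gives (ii), because each of the $R$ primes contributes at least $\log p/[K':\Q]$.
\end{proof}

\subsection{Congruences}
Let $v\in\sP$, and fix a place $\bar v$ of $\bar K$ over it. By the formula \eqref{embed}, the totally definite space $\sV=F\varpi\oplus U$ lies in $\End^0(\sA_v)$. Through $\bar v$ it also lies in $(E\oplus U)\otimes\A_f^p$.

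Let $y=(g,\nu)$ have denominator prime to $p$. Then $\Lambda_y$ agrees with $\Lambda_0$ at $p$. Let $t=t_0\varpi+u\in\sV$, where $t_0$ and $u$ are $p$-integral and $Q(t)$ is a $p$-unit. Define a point $ty=(g',Q(t)\nu)$ by $g'=tg$ away from $p$ and $g'=g$ at $p$. Its lattice is $s_t\Lambda_y$ away from $p$, and $\Lambda_0$ at $p$.

\begin{lemma}\label{congruence}
If $P$ has integer coefficients and $P(ty)=0$, then $P(y)$ is divisible by $p$ at $\bar v$.
\end{lemma}
\begin{proof}
The quasi-isogeny $t$ is an automorphism of $\sA_v[p^\infty]$. So it induces an isomorphism between the reductions of $A_y$ and $A_{ty}$ which respects the polarizations. By Lemma \ref{frob} (iii), for $\sigma\in\Sigma$ it acts on $\Lie_\sigma(\sA_v)$ as
$$
\sigma(t_0\alpha)(e_--e_+)+\sum\sigma(u_i)e_i .
$$
Since $(e_--e_+)^2=0$, this anticommutes with $e_--e_+$. If $\sigma\in S$, the first term vanishes modulo $v$, so it anticommutes with $e_+$ too. Thus $t$ carries $\theta$ to $-\theta$, and $P(y)$ vanishes modulo $\bar v$. As $A_y$ is related to $\sA$ by isogenies of degree prime to $p$, the pair $(A_y,\theta)$ is defined at $\bar v$ over an unramified extension of $\Q_p$. So $P(y)$ is divisible by $p$.
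\end{proof}

\section{Definite lattices and the descent of the level}\label{lattices}
For a vector $z$ in a totally definite space, put $|z|=|Q(z)|^{1/2}$. We say that a lattice is \emph{spanned} by some of its vectors if they generate it after tensoring with $\Q$.

Every integral lattice in $F^k$, of any rank, lies in a maximal integral lattice, and the latter form finitely many isometry classes (\cite{OM}, \S103). Therefore:
\begin{itemize}
\item[($*$)] There is an integer $c_k>0$ such that every integral lattice in $F^k$ lies in $c_k^{-1}\sO^k$ with respect to a suitable orthonormal basis.
\end{itemize}
A totally positive $\xi\in\sO$ is a sum of four squares in $F$, by Hasse--Minkowski. By ($*$), $c_4^2\xi$ is then a sum of four squares in $\sO$.

Let $\Lambda$ be the lattice of a point, and suppose that it contains a lattice $Y$ of $E\otimes\A_f$. The dual of $\Lambda\cap U$ is $\pr_U\Lambda^\vee$, the index $[\Lambda^\vee:\Lambda]$ is constant, and $\pr_U\Lambda/(\Lambda\cap U)\cong\pr_E\Lambda/(\Lambda\cap E)$. Hence
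\begin{equation}\label{disc}
[(\Lambda\cap U)^\vee:\Lambda\cap U]\ll[Y^\vee:Y].
\end{equation}

\subsection{The number of points of a given level}
\begin{lemma}\label{number}
Let $b\in\sO$ be nonzero, of absolute norm $I$. The points $y$ with $\Lambda_y\supset bE_0$ give $O(I^{rk+C_0})$ isomorphism classes of pairs $(A_y,\pm\theta)$, where $C_0$ depends only on $d$.
\end{lemma}
\begin{proof}
A nonzero vector of $U$ is a quasi-isogeny of $\sA$ over $K$ which anticommutes with $\theta$. So we may move $\Lambda=\Lambda_y$ by any isometry of $U$. By ($*$) and \eqref{disc}, we may assume that $M=\Lambda\cap U$ is an $\sO$-sublattice of index $O(I^r)$ in $c_k^{-1}\sO^k$. There are $O(I^{r(k+1)})$ such sublattices.

Given $M$, the group $\Lambda/(bE_0\oplus M)$ is a subgroup of the discriminant group of $bE_0\oplus M$, which has order $O(I^{4r})$. It injects into $(bE_0)^\vee/bE_0$, so it has $rd$ generators. This leaves $O(I^{4r^2d})$ choices for $\Lambda$.

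The stabilizer of $\Lambda_0$ in $\Gamma(\A_{F,f})$ is compact modulo $F^*$. So $\Lambda$ determines $gT$ up to $F^*$ and a bounded number of choices. Then $\nu$ is determined up to a unit, and the squares of the units preserving $T$ do not change the isomorphism class.
\end{proof}

\subsection{Solving quadratic equations with small denominators}
The following lemma is the reason for taking $k$ large.

\begin{lemma}\label{completion}
Fix $0<\eta<1$ and $C_0>0$, and let $k$ be large in terms of $\eta$, $C_0$ and $d$. Let $\sV=U\oplus U'$ be an orthogonal sum, with a norm $|\cdot|$ on $\sV\otimes\R$ which extends that of $U$ and satisfies $|\pr_Uz|\leq|z|$. Let $M\subset\sV$ be an integral lattice with $[(M\cap U)^\vee:M\cap U]\ll X^{C_0}$. Let $\rho\leq4$ and $X^{4\eta}\leq N_0\ll X^{C_0}$, and suppose that we are given the following:
\begin{itemize}
\item vectors $x_1,\dots,x_\rho\in\sV$ with $(x_i,M)\subset\sO$ and $|x_i|\ll X^{C_0}$, such that $M$ is spanned by vectors $z$ with $|z|\ll X^\eta$ and $|(x_i,z)|\ll X^\eta\sqrt{N_0}$;
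\item a symmetric matrix $N\in M_\rho(\sO)$ such that all conjugates of the $N_{ii}$ lie between $N_0$ and $O(N_0)$, and $|N_{ij}|=o(N_0)$ for $i\neq j$.
\end{itemize}
Then there are a positive integer $m_1\ll X^{2\eta}$ and vectors $x_i'\in m_1^{-1}(M\cap U)$, orthogonal to all $x_j$ and with Gram matrix $N$, such that the sums $\tilde x_i=x_i+x_i'$ have the following properties.
\begin{itemize}
\item[(i)] There are $z_j\in M\cap U$ with $(\tilde x_i,z_j)=m_1\delta_{ij}$.
\item[(ii)] $M\cap\langle \tilde x_1,\dots,\tilde x_\rho\rangle^\perp$ is spanned by vectors of length $O(X^{7\eta})$.
\end{itemize}
\end{lemma}
\begin{proof}
By ($*$) we can choose an orthonormal basis of $U$ such that $\sO^k\cap M$ has index $O(X^{C_0})$ in $\sO^k$. Let $H=\lceil X^\eta\rceil$, and let $J\geq0$ be maximal with $H^J\leq\sqrt{N_0}X^{-2\eta}$. Split off $\rho(J+1)+4\rho^2$ disjoint blocks of $k'$ coordinates each, with $k'$ as large as possible. The number of blocks is bounded independently of $k$.

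For $z\in\Z^{k'}$ with entries in $[0,X^\eta]$, place a copy of $z$ in each block. Record the classes of these copies modulo $\sO^k\cap M$, and their products with the $x_i$. The number of possible records is $O(X^{C_1})$, with $C_1$ independent of $k$. For large $k$, two vectors have the same record. Their difference gives one vector in each block. These vectors lie in $M\cap U$, are orthogonal to each other and to all $x_i$, and have the same norm $q\in\Z$, with $0<q\ll X^{2\eta}$.

Name $\rho(J+1)$ of these vectors $z_{ij}$, for $1\le i\le\rho$ and $0\leq j\leq J$, and put $x_i''=\sum_jH^jz_{ij}$. The Gram matrix $N''$ of the $x_i''$ is diagonal, with entries $o(N_0)$. Let $N_1=\lfloor N_0/8\rfloor$. For $i<j$, subtract from the quadratic form with matrix $N-N''$, in variables $Z_i$, the two terms $\frac12(N_1\pm N_{ij})(Z_i\pm Z_j)^2$. What remains is diagonal with totally positive coefficients. So this form is a sum of $\rho^2$ terms $\xi\,l(Z)^2$, with $l$ an integral linear form and $\xi\in\frac12\sO$ totally positive.

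Put $m_1=2c_4q$. Each $\xi$ is $q$ times a sum of four squares from $m_1^{-1}\sO$. Using four unused block vectors for each term, we find vectors $x_i'''$ with Gram matrix $N-N''$. Take $x_i'=x_i''+x_i'''$. Then $(\tilde x_{i'},z_{ij})=qH^j\delta_{ii'}$, which gives (i).

Let $z$ be one of the given spanning vectors of $M$. The numbers $\kappa_i=m_1(\tilde x_i,z)$ lie in $\sO$ and have size $O(X^{3\eta}\sqrt{N_0})$. Expand them in base $H$, coordinatewise in a $\Z$-basis of $\sO$. This gives $\kappa_i=\sum_{j\le J}\kappa_{ij}H^j$ with $\kappa_{ij}\in\sO$ and $|\kappa_{ij}|\ll X^{6\eta}$. The vector $qm_1z-\sum\kappa_{ij}z_{ij}$ is orthogonal to all $\tilde x_i$ and has length $O(X^{7\eta})$. These vectors, together with the multiples of the $Hz_{ij}-z_{i,j+1}$ by a $\Z$-basis of $\sO$, span the lattice in (ii).
\end{proof}

\subsection{The descent}
Fix a prime $\fl$ of $F$. A \emph{level} is a lattice $Y$ in $E\otimes\A_f$ which agrees with $E_0$ away from $\fl$.

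\begin{definition}
A point with lattice $\Lambda$ is \emph{$(Y,\eta)$-admissible} if
\begin{itemize}
\item[(a)] there is a positive integer $m\leq X^\eta$ with $mY\subset\Lambda$ and $m(\Lambda_\fl\cap E_\fl)\subset Y_\fl$;
\item[(b)] $\Lambda\cap U$ is spanned by vectors of length at most $X^\eta$.
\end{itemize}
\end{definition}

\begin{proposition}\label{descent}
Let $0<\eta\leq\eps/100$ with $\eps<1$, and let $k$ be large in terms of $\eta$ and $d$. Let $v\in\sP$ have norm $p\in(X/2,X]$, and fix $\bar v$. Let $b,b'$ be balanced generators of powers of $\fl$, with $b'\mid b$, $|b'|\gg X^{n/2d+\eps}$ and $|b|\ll X^{32}$. Let $Y$ be a level and $y_*\in E_\fl$ a vector such that
$$
bE_0\subset Y,\qquad (Y_\fl,\varpi)\subset b\sO_\fl,\qquad (y_*,\varpi)=1,\qquad by_*\in Y_\fl,
$$
and such that the level $Y'=Y+\sO_\fl\, b'y_*$ is integral.

Let $y$ be $(Y,\eta)$-admissible, with denominator prime to $p$ and at most $X^C$. Then for large $X$ there is $t$ as in Lemma \ref{congruence} such that $ty$ is $(Y',10\eta)$-admissible. The denominator of $ty$ is at most $X^{C'}$, with $C'$ depending only on $C$ and the fixed data.
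\end{proposition}
\begin{proof}
Write $\Lambda=\Lambda_y$ and $\sV=F\varpi\oplus U$. For $z\in\sV$ let $z_0$ be its coefficient of $\varpi$. Let $M\subset\sV$ be the $\sO$-lattice which is $\Lambda\cap\sV$ away from $p$, and $\sO\varpi\oplus\sO^k$ at $p$. It is integral, and $M\cap U=\Lambda\cap U$.

Choose a constant integer $c$ with $c\Lambda_0^\vee\subset\Lambda_0$ such that $c/a$ is integral away from $p$. Put $\beta=cmb'$. Away from $p\fl$ we have $m\varpi\in\Lambda$ and $az_0=(z,\varpi)$. Hence
\begin{equation}\label{z0}
\beta z_0\text{ is integral at }\mathfrak q\quad\text{for all }z\in M_{\mathfrak q},\ \mathfrak q\neq\fl .
\end{equation}

\emph{Step 1: an approximate solution.} At $\fl$, condition (a) gives
$$
\pr_E\Lambda=(\Lambda^\vee\cap E)^\vee\supset cmY^\vee .
$$
The lattice $Y^\vee_\fl$ contains $\varpi/b$ and $b'y_*$. The first vector shows that there is $z^*\in M$ with $z^*_0=cm/b$; away from $\fl$ there is no obstruction. We have $|a|\asymp X^{n/d}$, so by (b) we may assume $|z^*|\ll X^\eta$. Hence $M$ is spanned by vectors of length $O(X^\eta)$, and its covering radius is $O(X^\eta)$. The second vector shows that there is $u^*\in U$ with $\beta y_*+u^*\in\Lambda_\fl$ and with $u^*\in\Lambda$ away from $\fl$.

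Choose $t'\in\beta^{-1}(u^*+M)$ so that $x_1=\beta(t'+\varpi/a)$ has length $O(X^\eta)$. After adding $jz^*/\beta$ for some $0\leq j\leq d$, we may assume that $t'_0$ is a unit at all primes over $p$. By construction,
\begin{equation}\label{coset}
\beta(y_*+t')\in\Lambda_\fl,\qquad \beta t'\in M\text{ away from }\fl .
\end{equation}

\emph{Step 2: an exact solution.} Put
$$
N=\beta^2/a-Q(x_1)=-Q(\beta t')-2\beta^2t'_0 .
$$
Away from $\fl$, this is integral by \eqref{z0} and \eqref{coset}. At $\fl$ it equals $Q(\beta y_*)-Q(\beta(y_*+t'))$, which is integral too. In the same way, for $z\in M$ the number $(x_1,z)=(\beta t',z)+\beta z_0$ is integral away from $\fl$, and at $\fl$ it equals $(\beta(y_*+t'),z)$. So $N\in\sO$ and $(x_1,M)\subset\sO$.

The number $\beta^2/a$ is totally positive and balanced, of size $\gg X^{2\eps}$, while $|Q(x_1)|\ll X^{2\eta}$. In view of \eqref{disc}, Lemma \ref{completion} applies with $\rho=1$ and with $C_0$ depending only on $d$. Let $m_1$, $x_1'$ and $z_1$ be as in that lemma, and put $t=t'+x_1'/\beta$. Then
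$$
\tilde x_1=\beta(t+\varpi/a),\qquad Q(\tilde x_1)=\beta^2/a .
$$
This says that $Q(t)=-2t_0=-2t'_0$, which is a $p$-unit. As $m_1<p$, the vector $t$ is $p$-integral. So $ty$ is defined. The coordinates of $t$ have height $X^{O(1)}$, which gives the bound on the denominator.

\emph{Step 3: admissibility.} Let $\Lambda'$ be the lattice of $ty$. From $Q(t)=-2t_0$ we get
\begin{equation}\label{reflect}
s_t(x)=x+(x,\varpi)\,t\quad\text{for }x\in E\otimes\A_f^p .
\end{equation}
Put $m'=cmm_1$. By \eqref{coset}, $m't\in M$ away from $\fl$, and $m'b'(y_*+t)\in\Lambda_\fl$. Since $by_*\in Y_\fl$, we also have $m'bt\in\Lambda_\fl$. With \eqref{reflect} this gives $m'Y'\subset\Lambda'$.

Conversely, let $x\in\Lambda'_\fl\cap E_\fl$. Pairing $s_t(x)\in\Lambda_\fl$ with $z_1$ shows that $m_1(x,\varpi)\in\beta\sO_\fl$. So $m_1(x,\varpi)y_*\in Y'_\fl$. The vector $m'm_1(x-(x,\varpi)y_*)$ then lies in $\Lambda'_\fl$, and it is fixed by $s_t$. Hence it lies in $\Lambda_\fl\cap E_\fl\subset m^{-1}Y_\fl$. Thus (a) holds for $ty$ with the integer $mm'm_1\ll X^{6\eta}$.

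Finally, $s_t(\varpi)=\varpi+at$ is proportional to $\tilde x_1$, and $s_t$ preserves $M$ at $p$. So $\Lambda'\cap U=s_t(M\cap\tilde x_1^\perp)$, and (b) follows from Lemma \ref{completion} (ii).
\end{proof}

\section{An auxiliary modular form and the count of non-ordinary primes}\label{final}
\subsection{Points of high level}
\begin{proposition}\label{dense}
Let $0<\eta<1$, and let $k$ be large in terms of $\eta$ and $d$. Let $b$ be a balanced generator of a power of $\fl$ with $X^{30}\leq|b|\ll X^{32}$. Let $Y$ be a level such that $bE_0\subset Y\subset m_0^{-1}bE_0$ for an integer $m_0\ll X^\eta$. Then every $u^0\in\St_\R$ outside a set of measure $o(1)$ is within $O(X^{-10})$ of an $F$-rational $u$, of height $X^{O(1)}$, such that $y_u$ is $(Y,10\eta)$-admissible.
\end{proposition}
\begin{proof}
Fix an orthogonal basis $\zeta_1,\dots,\zeta_r\in E_0$ of $E$, and a norm on $(E\oplus U)\otimes\R$ as in Lemma \ref{completion}. Put $u^0_i=u^0(\zeta_i)$. We claim that, outside a set of measure $o(1)$, the lattice $\Lambda_0$ is spanned by vectors $z$ with
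\begin{equation}\label{generic}
|z|+X^{10}\max_i|(u_i^0,z)|\ll X^\eta .
\end{equation}
If this fails, Mahler's transference theorem gives a nonzero $z$ in the $\Z$-dual of $\Lambda_0$, and $\gamma\in(F\otimes\R)^r$, with $|\gamma|\leq X^{10}$ and $|z-\sum\gamma_iu_i^0|\leq X^{-\eta}$. Necessarily $|\gamma|\gg1$. At the cost of a constant factor we may take $\gamma$ in a fixed net of $O(X^{11rd})$ elements.

Fix $\gamma$, and put $\gamma_\sigma=X^{-\eta}+\max_i|\sigma(\gamma_i)|$. The $U$-component of $z$ has $O((1+\prod_\sigma\gamma_\sigma)^k)$ possible values. The $U$-components of the $u_i^0$ are part of a coordinate system on $\St_\R$. So each value accounts for a set of measure $O(\prod_\sigma(X^{-\eta}/\gamma_\sigma)^k)$. Since some $\gamma_\sigma\gg1$, the total measure is $O(X^{11rd-\eta k})$. The claim follows.

Let $u^0$ satisfy the claim. The Gram map is a submersion, so we can move the $u_i^0$ by $O(X^{-20})$ and thereby lower their Gram matrix by $X^{-20}$ times the identity at every real place. Multiply the resulting vectors by $b$, and round them to vectors $x_i\in\Lambda_0$. Then
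$$
N_{ij}:=b^2(\zeta_i,\zeta_j)-(x_i,x_j)=b^2X^{-20}\delta_{ij}+O(|b|).
$$
By \eqref{generic}, Lemma \ref{completion} applies to $M=\Lambda_0$ with $\rho=r$ and $N_0\asymp|b|^2X^{-20}$. Define $u(\zeta_i)=\tilde x_i/b$. This is an isometric embedding within $O(X^{-10})$ of $u^0$.

We now use \eqref{yu}. The vectors $m_1b\zeta_i$ lie in $u^{-1}(\Lambda_0)$. If $\sum\xi_i\zeta_i$ lies in $u^{-1}(\Lambda_0)$, then pairing with the $z_j$ gives $m_1\xi_j\in b\sO$. This proves (a). Condition (b) is Lemma \ref{completion} (ii).
\end{proof}

\begin{lemma}\label{zeros}
There are a cube $\mathcal K$ around $u_*$ in a real analytic chart of $\St_\R$ and a constant $C$ with the following property. Let $P\neq0$ be a polynomial on $\C^{hk}$ of degree at most $\Delta$, with $\Delta\ge1$. Divide $\mathcal K$ into equal cubes of side at most $1/(C\Delta)$. Then $P\circ\Phi$ has a zero in fewer than half of them.
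\end{lemma}
\begin{proof}
We use the following special case of Yomdin's discrete Remez inequality \cite{Yo}. There is a constant $C_1\geq1$, depending only on the dimension $l$, with this property. If $P'$ has degree at most $N$, and $Z\subset[-1,1]^l$ meets at least half of the cubes of a subdivision of side at most $1/(C_1N)$, then the supremum of $|P'|$ on $[-1,1]^l$ is at most $C_1^N\sup_Z|P'|$. After enlarging $C_1$, the same bound holds for the supremum on the complex unit polydisc.

Scale the chart so that $\Phi$ is holomorphic and bounded on the polydisc of radius $4C_1$, and take $\mathcal K=[-1,1]^l$. Normalize $P$ so that $\phi=P\circ\Phi$ has supremum one on the unit polydisc. The image of this polydisc under $\Phi$ contains a ball. So $|\phi|\leq C_2^\Delta$ on the large polydisc, with $C_2$ independent of $P$. On the unit polydisc, the Taylor polynomial of $\phi$ of degree $N$ therefore differs from $\phi$ by at most $(4C_1)^{-N}C_2^\Delta$. If $\phi$ vanishes on a set $Z$ as above, then
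$$
1\leq(C_1^N+1)(4C_1)^{-N}C_2^\Delta .
$$
This is false when $N$ is a large fixed multiple of $\Delta$.
\end{proof}

\subsection{Proof of Theorem \ref{count}}
It suffices to bound the number $R$ of primes $v\in\sP$ of norm in $(X/2,X]$. Fix a small $\eps>0$. Exponents written $O(\eps)$ have implied constants depending only on $d$. Put
$$
j_0=\Big\lceil\frac n{2d\eps}\Big\rceil+1,\qquad j_1=\Big\lceil\frac{31}\eps\Big\rceil,\qquad J=r(j_1-j_0),\qquad \eta=10^{-J-2}\eps .
$$
Fix $\lceil3n/\eta\rceil$ primes of $F$. Then fix $k>1/\eps$, large enough for Propositions \ref{descent} and \ref{dense} with each of the parameters $\eta,10\eta,\dots,10^J\eta$.

\emph{Step 1: making the Frobenius vectors congruent.} Consider the number $\alpha Q(w)$ in Case (I), and $Q(w)$ in Case (II). It is a nonzero element of $\sO$ of norm $O(X^{3n/2})$. So for one of the fixed primes $\fl$, its $\fl$-part has norm $O(X^{\eta/2})$. Keeping a positive proportion of the $v$, we may assume that $\fl$ is the same for all of them.

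By Lemma \ref{irred}, the affine span of the Galois orbit of a nonzero vector of $W_\fl$ is $W_\fl$. So $r$ conjugates of $\varpi$ form a basis of $E_\fl$. The primitive vectors of $W_{0,\fl}$ form a compact set. Hence we can choose these conjugates so that their determinant has valuation at most
$$
\mathrm{ord}_\fl\,\alpha+\tfrac32\,\mathrm{ord}_\fl\,Q(w)+O(1),
$$
where the first term is omitted in Case (II). So there is a power $\fd$ of $\fl$, independent of $v$ and of norm $O(X^\eta)$, such that the lattice they generate contains $\fd E_{0,\fl}$.

Let $\fr$ be a principal power of $\fl$ of norm $\asymp X^{d\eps}$. Keeping $\gg RX^{-O(\eps)}$ of the primes, we may assume that the $r$-tuples of conjugates are all congruent modulo $\fr\fd E_{0,\fl}$ to one of them, say $(\varpi_1,\dots,\varpi_r)$. Let $y_1,\dots,y_r\in E_\fl$ be the dual basis. Let $K'$ be the field cut out by the action of $\Gal_K$ on $E_0/\fr\fd E_0$. Its degree is $\ll X^{O(\eps)}$. Conjugating $\varpi$ amounts to changing $\bar v$. So for each remaining $v$ and each $i$, there is a prime $v_i$ of $K'$ over $v$ such that, for every $\bar v$ over $v_i$,
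\begin{equation}\label{pairing}
(y_l,\varpi)\equiv\delta_{li}\pmod{\fr}\qquad(1\leq l\leq r).
\end{equation}

\emph{Step 2: a chain of levels.} Let $b_j$ be a balanced generator of $\fr^j$, so that $|b_j|\asymp X^{j\eps}$. Let $Y_0$ be the level whose $\fl$-part is $\bigoplus_l\sO_\fl b_{j_1}y_l$. Replace the coefficient $b_{j_1}$ by $b_{j_1-1}$ for $l=1,\dots,r$ in turn, and continue in this way down to $b_{j_0}$. We obtain levels $Y_0\subset\dots\subset Y_J$ with $Y_J\supset b_{j_0}E_0$. They are integral, because $\fd y_l\subset E_{0,\fl}^\vee$ and $\fr$ is a much higher power of $\fl$ than $\fd$.

Suppose that the step from $Y_\mu$ to $Y_{\mu+1}$ changes the coefficient of $y_i$ from $b=b_j$ to $b'=b_{j-1}$. By \eqref{pairing}, it satisfies the hypotheses of Proposition \ref{descent} at every $\bar v$ over $v_i$, with $y_*=y_i/(y_i,\varpi)$.

Let $\mathcal T_\mu$ be the set of $(Y_\mu,10^{\mu+1}\eta)$-admissible points of denominator at most $X^{C(\mu)}$. Here $C(0)$ is chosen so that $\mathcal T_0$ contains the points given by Proposition \ref{dense}, and $C(\mu+1)$ is obtained from $C(\mu)$ by Proposition \ref{descent}.

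\emph{Step 3: the auxiliary form.} Consider all points of denominator at most $X^{C(J)}$ whose lattice contains $mb_{j_0}E_0$ for some integer $m\leq X^\eps$. This set contains $\mathcal T_J$ and is stable under $\Gal_K$. By Lemma \ref{number}, the associated projective points $(f_0(y):\dots:f_{hk}(y))$, together with their conjugates over $\Q$, number
$$
\ll X^{(rn/2+O(\eps))k}.
$$
By Lemma \ref{liouville} (i), they have height $O(\log X)$. Points at which all $f_i$ vanish impose no condition in what follows.

There are $\gg\Delta^{hk}$ monomials of degree $\Delta$. So for some
$$
\Delta\ll X^{\frac{rn}{2h}+O(\eps)}
$$
there are at least twice as many monomials as projective points. Siegel's lemma, applied to this Galois stable system of linear equations (see \cite{BV}), gives a homogeneous polynomial $P\neq0$ of degree $\Delta$, with integer coefficients of size $X^{O(\Delta)}$, which vanishes on $\mathcal T_J$.

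\emph{Step 4: extrapolation.} Suppose that $R\geq\Delta X^{c\eps}$, where $c$ is a large constant depending only on $d$. We show by descending induction that $P$ vanishes on every $\mathcal T_\mu$.

Assume that it vanishes on $\mathcal T_{\mu+1}$. Let $y\in\mathcal T_\mu$, and let $i$ be the index belonging to this step. The denominator of $y$ is prime to $p$ for all but $O(1)$ of the remaining $v$. For these $v$ and every $\bar v$ over $v_i$, Proposition \ref{descent} gives $t$ with $ty\in\mathcal T_{\mu+1}$. By Lemma \ref{congruence}, $P(y)$ is divisible by $p$ at $\bar v$. The number of these primes $v_i$ is $\gg RX^{-O(\eps)}$, which exceeds $[K':\Q]\Delta$ by a positive power of $X$. So $P(y)=0$ by Lemma \ref{liouville} (ii).

Thus $P$ vanishes on $\mathcal T_0$. Divide $\mathcal K$ into cubes of side $\asymp X^{-2}$. By Proposition \ref{dense} and Lemma \ref{coordinates}, the function $P(1,\Phi)$ has a zero in all but a proportion $o(1)$ of them. Since $rn/2h\leq1$, we have $\Delta=o(X^2)$. For large $X$ this contradicts Lemma \ref{zeros}. Hence
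$$
R\ll X^{\frac{rn}{2h}+O(\eps)} .
$$
This proves Theorem \ref{count}, and with it Theorems \ref{main} and \ref{strata}. \qed

\end{document}
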